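# The Hurwitz existence problem in genus at least three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Riemann–Hurwitz formula is the only obstruction to the existence of a branched cover of the sphere by a surface of genus at least 3, apart from one classical family in degree 4. The bound 3 is optimal. In genus 2, all but finitely many exceptions belong to one explicit family. The main tool is an extension theorem, proved by wildly ramified gluing of Berkovich curves, which completes a partial solution of degree m to a solution of degree p+m for a prime p>m.

## 1. Introduction

For a partition λ of d, let ℓ(λ) be its number of parts and put v(λ)=d−ℓ(λ). Exponents denote repeated parts. A *datum* of degree d and genus g≥0 is a list of partitions λ₁,…,λₙ of d, none equal to (1^d), with

$$\sum_i v(\lambda_i)=2d-2+2g .$$

It is *realizable* if it is the list of ramification profiles of a connected branched cover of P¹(C), and *exceptional* otherwise. The Hurwitz existence problem (1891) asks for the exceptional data. It is also the obstruction to lifting tropical morphisms that remains after the lifting theorem of Amini, Baker, Brugallé and Rabinoff [ABBR].

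The main general results known are the following.

* Edmonds, Kulkarni and Stong [EKS] proved that a datum is realizable if d≠4 and g≥(d−1)/2. They also showed that the analogous problem over an orientable target of positive genus has no exceptions.
* Data containing a partition with at most two parts were settled in [EKS], by Pakovich [Pa], and by Baroni and Petronio [BP].
* Song, Wen and Zhang [SWZ] recently proved the prime degree conjecture of [EKS]: every datum of prime degree is realizable.

In composite degree, Zieve has conjectured an arithmetic sufficient condition (see [LSXYZ]). To my knowledge, no lower bound on the genus independent of the degree was known to suffice. We find the optimal one.

**Theorem A.** *A datum of genus g≥3 is realizable unless d=4 and the datum is (2,2),…,(2,2),(3,1).*

That degree 4 family is exceptional [EKS]. Theorem A fails in genus 2 in every even degree d=2k≥8, because of the datum

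$$(2^k),\ (2^k),\ (2^k),\ (5,3,2^{k-4}).\tag{1}$$

Indeed, a quadratic differential with simple poles at the four branch points would pull back to one with divisor 3P+Q, where P≠Q. This is impossible in genus 2, where every holomorphic quadratic differential is a product of two holomorphic 1-forms.

**Theorem B.**

(a) *Apart from the family (1), there are only finitely many exceptional data of genus 2.*

(b) *For all sufficiently large d prime to 6, every datum of degree d and genus 1 is realizable.*

The condition on d in (b) is necessary. The genus 1 data (2^k),(5,3,2^{k−4}),(k,k) and (3^k),(3^k),(4,2,3^{k−2}) are exceptional [BP, IKRSS]. We do not determine the finite set in (a), and genus 0 and the rest of genus 1 remain open.

Theorem A proves Zieve's conjecture in genus at least 3, and shows that its arithmetic hypotheses are unnecessary there when d≠4. In the setting of [ABBR] with residue characteristic 0, it shows that a source vertex of genus at least 3 and local degree other than 1 or 4 imposes no obstruction to lifting beyond the local Riemann–Hurwitz inequality.

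Both theorems come from the following principle.

**Definition.** A *seed* of degree m for a datum (λ₀,λ₁,λ_∞) is a connected cover φ: Z→P¹ of degree m, unramified outside {0,1,∞}, together with a nonempty set E⊂φ⁻¹{0,1,∞} of *free points*. We require that, for each i, the local degrees at the non-free points over i form a submultiset of λᵢ. The *cost* of the seed is g(Z)+|E|−1.

**Theorem C (extension theorem).** *Let d=p+m, where p is an odd prime and 0<m<p. A three-point datum of degree d and genus g is realizable if it has a seed of degree m and cost at most g.*

We prove Theorem C in §2 and construct seeds of cost at most 3 in §3. Sections 4 and 5 prove Theorems A and B for three branch points, and §6 treats more branch points.

The proof of Theorem C builds on several earlier ideas. The picture of an inseparable core with separable tails is due to Raynaud [Ra] and Wewers [We]. It was applied to the case m=0 in [SWZ], using Henrio's moment equations [He], and our tails (i) and (iii) follow that approach. Regluing the target together with the source is the method by which Brezner and Temkin [BT] extended [ABBR] to wild covers. The new ingredients are the seed, the removal of resonances in §2.1, and the seed constructions.

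## 2. Proof of the extension theorem

### 2.1. Preparing the seed

For i∈{0,1,∞}, let Aᵢ be what remains of λᵢ after deleting the local degrees of the non-free points over i. Let Bᵢ be the multiset of local degrees of the free points over i. Then ΣAᵢ=p+ΣBᵢ.

A *resonance* is a pair of nonempty submultisets A′⊂Aᵢ, B′⊂Bᵢ with the same sum s. If there is one, choose it with s minimal. Let σ be the part of the monodromy at i formed by the cycles in B′. Number its s sheets so that these cycles are consecutive intervals, each cycled in increasing order. Let τ be the analogous permutation of {1,…,s} of type A′.

With c=(1 2 … s), we have σ=cκ_B and τ=cκ_A, where κ_B and κ_A are cycles on the right endpoints of the respective intervals. By minimality, the only common right endpoint is s. Hence σ=τκ, where κ=κ_A⁻¹κ_B is a cycle of length r=ℓ(A′)+ℓ(B′)−1.

Replace σ by τ, and add a new branch point with monodromy κ. The cover stays connected. Declare the cycles of τ non-free and the r-cycle free. (If r=1, this means marking one point in a new unramified fibre.) The genus rises by ℓ(B′)−1 and |E| drops by the same amount, so the cost is unchanged.

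Repeat until no resonance remains, updating Z, E, Aᵢ and Bᵢ. We now have q≥0 extra branch points, carrying free cycles of lengths r₁,…,r_q. Moreover:

> (∗) The integers a (a∈Aᵢ) and −b (b∈Bᵢ) have sum p, and no nonempty proper subfamily has sum divisible by p.

Indeed, a subsum lies strictly between −p and 2p. If it is divisible by p, then it or the complementary subsum is 0, which gives a resonance.

Put hᵢ=ℓ(Aᵢ)+ℓ(Bᵢ)−1≥0 and γ=g−cost≥0. Subtracting the Riemann–Hurwitz formula of the seed from that of the datum gives

$$\sum_i\big(\ell(A_i)-\ell(B_i)\big)=p-2g+2g(Z)-\sum_j(r_j-1).$$

Put wⱼ=rⱼ+1 for j≤q. If γ>0, add one more number w_{q+1}=2γ. Call the resulting list w₁,…,wₙ and its sum w. Since Σℓ(Bᵢ)=|E|−q, the last identity becomes

$$h_0+h_1+h_\infty+w=p-1,\qquad\text{with all } w_j\ge2 .\tag{2}$$

### 2.2. Annuli

Let K be a sufficiently large finite extension of the completed maximal unramified extension of Q_p. Let O be its valuation ring and k its residue field, which is algebraically closed. A bar denotes reduction.

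A *thin annulus* is an annulus 1−ε<|T|<1, where ε may be decreased at will. Let 𝓡 be the ring of Laurent series over O that converge on some thin annulus. It is a henselian discrete valuation ring with residue field k((T)) [Ke, §15.1]. If F∈𝓡 and F̄ has order e>0, then |F|=|T|^e for |T| near 1, and F is a finite map of degree e between thin annuli.

If p∤e, such a cover is isomorphic over the target to T↦T^e [ABBR, §6]. For h>0 prime to p, say that F has *type h* if ord F̄=p and ord F̄′=p+h−1.

**Lemma 1** (compare [BT]). *Two maps of type h are isomorphic, through automorphisms of the source and target thin annuli that preserve absolute values.*

*Proof.* We first bring F̄ to the form T^p+T^{p+h} by changes of variable in source and target. By scaling, make the coefficients of these two monomials equal to 1.

For j≥2, a substitution F̄↦F̄−cF̄^j removes the term T^{pj} and leaves lower terms unchanged. Differentiation shows that it changes terms with exponent prime to p only in degrees at least pj+h. So we can arrange that

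$$\bar F=T^p+T^{p+h}\big(1+O(T^r)\big),\qquad r\ge1 .$$

Choose T₁=T(1+O(T^r)) so that the second summand is T₁^{p+h}. Then T^p−T₁^p involves only terms T₁^{pj} with j≥r+1. Removing them returns us to the displayed form, with pr in place of r. The iteration converges.

Lift the change of target variable to a series ψ∈X·O[[X]]^×. By Hensel's lemma, the equation θ^p+θ^{p+h}=ψ(F) has a solution θ∈𝓡 whose reduction has order 1. So θ is a coordinate on a thin annulus, and F is isomorphic to θ↦θ^p+θ^{p+h}. ∎

### 2.3. The core

**Lemma 2.** *Let η be a nonzero rational differential on P¹ over k with at least two poles. Suppose that it has at most one zero, of order e≤p−1. Then η has a nonzero residue.*

*Proof.* Put the zero at ∞. If there is none, let ∞ be any regular point and set e=0. The pole orders sum to e+2, so each is at most p. If all residues vanish, partial fractions give η=dF with F(∞)=0 and deg F≤e. Then F vanishes at ∞ to an order at most e<p, so dF vanishes there to order less than e. This is a contradiction. ∎

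Put u=p−1−h₀ and v=p−1−h₁. By (2), u,v≥w.

**Lemma 3.** *There are t₁,…,tₙ∈O such that 0,1,∞,t₁,…,tₙ have distinct reductions, and a function*

$$f=y^p+p\,\Phi(y),\qquad \Phi\in O\Big[y,\ \prod_j(y-t_j)^{-1}\Big],$$

*such that f′/p is a unit of O times* $R=y^u(y-1)^v\prod_j(y-t_j)^{-w_j}$.

*Proof.* Draw a planar dessin with a black and a white vertex joined by n+1 edges. Add u−n pendant edges at the black vertex and v−n at the white vertex. By (2), they can be distributed so that the faces have degrees w₁−1,…,wₙ−1 and p+h_∞. Place the two vertices at 0 and 1, and the last face at ∞. The derivative of the Belyi function is then a multiple of R, for certain distinct algebraic numbers tⱼ≠0,1. Thus R dy has no residues.

Suppose two of the points 0,1,∞,tⱼ have the same reduction. Inside that residue class, take a smallest closed disc containing at least two of the points. Choose a coordinate s on P¹ in which this is the unit disc. The points in the disc now have distinct reductions, and at most one of them belongs to {0,1,∞}. A scalar multiple of R dy reduces to a form

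$$\eta=(s-s_0)^e\prod_{j\in J}(s-s_j)^{-w_j}\,ds$$

with zero residue at each sⱼ, j∈J. Either the first factor is absent and |J|≥2, or J≠∅ and e∈{u, v, −(p+h_∞+1)}.

If e=−(p+h_∞+1), multiply η by (s−s₀)^{2p}. Since wⱼ≤p, the residues at the sⱼ remain zero, and e becomes p−1−h_∞. So whenever the first factor is present we have w≤e≤p−1, and η also has a pole at infinity. In every case η has at least two poles, at most one zero, and no residues. This contradicts Lemma 2.

The reductions are therefore distinct, and the partial fraction expansion of R is integral. Its polynomial part has degree p−1+h_∞≤2p−2. Let c be the coefficient of y^{p−1} in it. Every other term has an integral primitive.

If c̄=0, then R̄ dy is exact, and hence so is R̄ dy/(y(y−1))^p. The latter form has poles at 0 and 1, and its only possible zero is at ∞, of order p−1−h_∞. This again contradicts Lemma 2. So c is a unit, and we take f=(p/c)∫R dy. ∎

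Let 𝒫={0,1,∞,t₁,…,tₙ}, and put h_P=p−1+wⱼ for P=tⱼ. Every nonzero h_P is prime to p.

Let x be the coordinate on the target. For finite P, put s=y−P and x_P=x−b_P, where b_P is the constant term of the Laurent expansion of f at P. For P=∞, put s=1/y, x_P=1/x and b_P=∞. The points b_P have distinct reductions, because b_P reduces to P̄^p. Lemma 3 gives

$$x_P\circ f=s^p\big(1+p\,s^{-h_P}U_P(s)\big)^{\pm1},\qquad U_P\in O[[s]],\tag{3}$$

where U_P is a unit if h_P>0. The exponent is −1 only at ∞.

For each P with h_P>0, choose π_P with π_P^{h_P}=p. Remove the disc |s|≤|π_P| from the source and the disc |x_P|≤|π_P|^p from the target. Call the remaining connected open sets W and V.

By (3), |x_P∘f|=|s|^p on the part of W in the residue class of P. Outside these classes, f reduces to y^p. So f maps W into V and the boundary of W outside V. Hence W is open and closed in f⁻¹(V), and f: W→V is finite of degree p. It is unramified except at those P with h_P=0, where it is totally ramified. For such P we have A_P=(p) and B_P=∅.

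At the end corresponding to P, use the coordinates T=π_P/s and X=π_P^p/x_P. Then (3) reads

$$X=T^p\big(1+T^{h_P}U_P(\pi_P/T)\big)^{\mp1},$$

which is a map of type h_P.

### 2.4. The tails

For each P with h_P>0 we construct a connected curve with good reduction and a function G on it, with the following properties.

1. G has one pole of order p. Its other pole orders are the local degrees of the free points associated with P.
2. The set |G|>1 is the union of the residue discs of the poles, which are distinct. At a pole of order e we have 1/G∈T^e·O[[T]]^×. At the pole of order p, the map 1/G has type h_P.
3. If P∈{0,1,∞}, the zeros of G have multiplicities A_P, and all other critical points satisfy |G|>1. If P=tⱼ, all critical points satisfy |G|>1.

**(i) P∈{0,1,∞}.** Let e₁,…,e_N be the integers in (∗), so N=h_P+1. Set ᾱ_N=0. The N−2 homogeneous equations

$$\sum_\nu e_\nu\bar\alpha_\nu^{\,j}=0\qquad(1\le j\le N-2)$$

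in N−1 unknowns have a nonzero solution over k. The equation with j=0 holds as well.

The ᾱ_ν are distinct. Otherwise they take between 2 and N−1 values. The Vandermonde determinant then shows that the e_ν belonging to each value sum to zero in k, contrary to (∗).

Choose lifts α_ν∈O and put G=∏(Y−α_ν)^{e_ν}. Expanding at infinity shows that

$$\bar G'/\bar G=c\Big/\prod_\nu(Y-\bar\alpha_\nu),\qquad c\in k^\times .\tag{4}$$

So all zeros of G′/G have |Y|>1. In the coordinate T=1/Y, the form d(1/Ḡ) has order p+N−2=p+h_P−1. This gives properties 1–3.

**(ii) P=tⱼ with j≤q.** Take G=Y^p+Y^{−rⱼ}. Its critical points other than the poles have |Y|>1. The map 1/G=T^p/(1+T^{p+rⱼ}) has type p+rⱼ=h_P.

**(iii) P=t_{q+1}.** Apply construction (i) to the partition (1^{2γ+1},2^{(p−1)/2−γ}) of p. It gives a polynomial HQ², with H and Q monic, deg H=2γ+1, and H̄ squarefree. By (4), H′Q+2HQ′ reduces to a nonzero constant.

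On the hyperelliptic curve z²=H(Y), take G=zQ. Its only pole has order p, and

$$dG=(H'Q+2HQ')\,\frac{dY}{2z}.$$

So its critical points have |Y|>1. At infinity, d(1/Ḡ) has order 2p+2γ−2=p+h_P−1, as required.

### 2.5. Gluing

We now work over C_p. By the Riemann existence theorem, we may place the branch points of the prepared seed at b₀, b₁, ∞ and b_{t_j} (j≤q). These have distinct reductions. Since m<p, the monodromy group has order prime to p, so the cover has tame good reduction [SGA1, XIII]. Over the residue disc of each b_P, it is therefore a disjoint union of discs mapping by power maps, one for each point over b_P. In particular Z_V=φ⁻¹(V) is the complement of finitely many disjoint closed discs in Z, and so is connected.

Consider the cover W ⊔ Z_V→V, of degree p+m. Over the thin annulus at the end P, it consists of one map of type h_P and one tame annulus for each point of φ⁻¹(b_P).

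Let Δ_P be the open disc {|X|>1−ε}∪{∞}. Over Δ_P, take the disjoint union of

* the restriction of the tail, with X=1/G, and
* one power map X=T^e for each non-free point over b_P, where e is its local degree.

For small ε, this cover is branched at most over X=∞. It is unbranched if P=tⱼ. Over the annulus 1−ε<|X|<1, it too consists of one map of type h_P and one tame annulus for each point of φ⁻¹(b_P), with the same degrees as before.

Lemma 1 gives an identification of the two target annuli that lifts to the wild annuli. It also lifts to the tame annuli, since these are determined by their degrees. Glue in this way at every end.

We obtain a finite morphism of smooth proper analytic curves, hence of algebraic curves, as in [ABBR, §7]. The target has genus 0, because it has a skeleton that is a star with rational residue curves.

The source is connected. Indeed, each restricted tail is connected and meets W. The curve Z_V meets some tail because E≠∅. Each remaining disc meets Z_V.

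There are three branch points. The profile over the i-th consists of Aᵢ and the non-free local degrees over i, so it is λᵢ. A field isomorphism C_p≅C gives the required complex cover. This proves Theorem C. ∎

## 3. Seeds of cost at most three

A three-point cover with a set of free points has *type (a,b,c)* if its non-free points over the three branch points have local degrees a, b and c respectively. In degree m there are at most ⌊m/a⌋, ⌊m/b⌋ and ⌊m/c⌋ such points.

**Proposition 4.** *There is a cover of genus 0 and degree m, with at most four free points, in each of the following cases:*

* *type (3,3,3) or (2,4,4), for every m≥6;*
* *type (2,3,c), for 1≤c≤6 and every m≥12, with at most ⌊(m−1)/6⌋ non-free points over the third branch point.*

*Proof.* **Type (3,3,3).** Draw j parallel circles on the sphere, each with one black and one white vertex. Join the white vertex of each circle to the black vertex of the next. This dessin has 3j−1 edges. All vertices and faces have degree 3, except one vertex and one face at each end. At either end we may add a pendant edge inside the end face, and its tip then replaces the end vertex as a free point. This gives every m.

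For the other types we glue a sphere from polygons, allowing monogons, digons, and sides folded onto themselves. Such a map defines a three-point cover whose degree is its *size*, the total number of sides. The local degrees are:

* over the first point, 2 for each ordinary edge and 1 for each fold;
* over the second, n for each n-gon;
* over the third, the degree (number of corners) of each vertex.

Folds, monogons and digons will always be free.

A boundary loop can be closed by a fold, by a monogon, or by a *cone*, which is a triangle with its other two sides glued around a free vertex of degree 1. These three *caps* have sizes 0, 1, 3, and add 0, 1, 2 to the degree of the base vertex.

We record a disc by the cyclic list of its boundary vertex degrees, so a triangle is [1,1,1]. We use the following operations.

| Operation | Effect on the list | Added size |
|---|---|---|
| add a triangle on an edge | a,b → a+1,1,b+1 | 3 |
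| add a digon on an edge | a,b → a+1,b+1 | 2 |
| fold an edge | a,b → a+b | 0 |
| close an edge by a monogon | a,b → a+b+1 | 1 |
| cover the vertex b by a triangle | a,b,c → a+1,c+1 | 3 |

The last operation creates an interior vertex of degree b+1.

**Type (2,4,4).** Stack j≥1 cylinders, each a square with two opposite sides glued, and cap both ends. Each cap produces two free points. For a cone these are its face and its tip, since its base vertex has degree 4. The cap sizes can total 0, 1, 2 or 3, so we get every m.

**Type (2,3,6).** Cut each of these squares along a diagonal. The tube has size 6j, with j−1 interior vertices of degree 6 and two boundary vertices of degree 3. Each cap produces two free points, counting its base vertex.

There is also a cap of size 5. Add a digon to a triangle to get [2,2,1], and glue together the two edges at a vertex of degree 2. This cap has two free points and gives its base vertex degree 6. Two caps can have any total size from 0 to 5, and in each case the bound on non-free vertices holds.

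**Type (2,3,c) with c≤3.** Identify the three corners of a triangle to a free vertex z, and cap its three sides. This gives every size from 3 to 8, with four free points. Along a side we may repeatedly insert a disc bounded by two edges, whose boundary vertices both become z. We use:

* for c=1, a triangle with one side closed by a cone, whose tip is now non-free;
* for c=2, two triangles glued along two sides;
* for c=3, a tetrahedron slit along an edge.

For c=3 we may also subdivide the original triangle into three. In all cases we can add any multiple 6j to the size, creating exactly j vertices of degree c.

**Type (2,3,4).** Folding an edge of a triangle gives [1,2], of size 3. Covering a vertex of a triangle gives [2,2], of size 6. Each of these discs contains one free point.

From a disc [z,2], add a triangle and cover the vertex that previously had degree 2. The result is [z+2,2]. The size has grown by 6, and there is one new interior vertex of degree 4.

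Repeat this step as needed. Then close the disc by gluing its two edges together, or with a digon, or with the disc [3,1] made of a triangle and a monogon. This adds 0, 2 or 4 to the size. Declare the two boundary vertices free. All residues modulo 6 occur, with at most four free points and at most (m−3)/6 non-free vertices.

**Type (2,3,5).** Two triangles form [2,1,2,1]. One fold gives a disc of size 6 with boundary degrees 1, 3, 2.

Given a disc with boundary degrees z, 3, 2, add a triangle on the edge between the first two vertices, and cover the second vertex. This adds 6 to the size, creates a vertex of degree 5, and leaves boundary degrees z+1, 2, 3.

After j such steps, close up with one of the following discs or its mirror image. Here i is the number of free points inside the disc.

| Size | Construction | Boundary | i |
|---|---|---|---|
| 3 | triangle | [1,1,1] | 0 |
| 5 | digon on [1,1,1] | [2,2,1] | 1 |
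| 6 | fold on [2,1,2,1] | [3,2,1] | 1 |
| 7 | monogon on [2,1,2,1] | [4,2,1] | 1 |
| 8 | digon on the disc [3,2,1] above | [3,3,2] | 2 |
| 10 | monogon and fold on the triangulated pentagon [3,1,2,2,1] | [5,2,3] | 2 |

In each row, i of the three boundary vertices can be given total degree 5. Declare the other 3−i free. With the initial fold, there are four free points. There are j+i≤⌊(m−1)/6⌋ non-free vertices, and the six sizes cover all residues modulo 6. ∎

## 4. Theorem A for three branch points

Suppose that (λ₁,λ₂,λ₃) is exceptional of genus g≥3. Since Σℓ(λᵢ)=d+2−2g, we have d≥7. Let p be the largest prime at most d, and put m=d−p. Then m<p by Bertrand's postulate, and m>0 by [SWZ]. By Theorem C, there is no seed of degree m and cost at most g.

We use these facts on prime gaps:

$$m\ge4\Rightarrow p\ge23,\quad m\ge6\Rightarrow p\ge89,\quad m\ge8\Rightarrow p\ge113,\quad m\ge14\Rightarrow p>27m.\tag{5}$$

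They follow from the table of first occurrences of prime gaps [LP] and from [Sc]. The record gaps 6, 8, 14, 18, 20, 22, 34, 36 begin at 23, 89, 113, 523, 887, 1129, 1327, 9551. Every gap beginning below 2010760 is at most 148. Beyond that point, the gap after p is less than p/16597.

We also use the fact that a datum with a one-part partition is realizable [EKS, Proposition 5.2]. Trivial partitions may be allowed here, since they can be deleted.

### Seeds with a full cycle

Take a cover with profiles (m),(m),(m) if m is odd, or (m),(m),(m−1,1) if m is even. Making all these points free gives a seed of cost ⌊m/2⌋+2. This cost exceeds g, so S=m+5−2g is at least 2.

Let kᵢ be the least number such that the kᵢ smallest parts of λᵢ have sum at least m. Suppose that kᵢ+kⱼ≥S for some i≠j. Write S=kᵢ′+kⱼ′ with 1≤kᵢ′≤kᵢ and 1≤kⱼ′≤kⱼ. Complete the kᵢ′−1 smallest parts of λᵢ to a partition of m by one free part, and do the same for j. As the third partition take (m), also free. This gives a seed of genus g−2 and cost g, a contradiction. Therefore

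$$k_i+k_j\le m+4-2g\le m-2\qquad(i\ne j).\tag{6}$$

In particular m≥4.

Let Rᵢ be λᵢ with its kᵢ smallest parts removed, and put rᵢ=ℓ(Rᵢ). Then ΣRᵢ≤p, and every part of Rᵢ is at least m/kᵢ>1. By (6) and the Riemann–Hurwitz formula,

$$r_1+r_2+r_3+k_l\ge p-2\qquad(l=1,2,3).\tag{7}$$

If m is 4 or 5, then (6) shows that two of the kᵢ equal 1 and the third is at most m−3. So Σrᵢ is at most 3p/4 or 11p/15 respectively. This contradicts (7), since p≥23.

From now on m≥6. Put M=⌊m/2⌋. By (6), if Rᵢ contains a 2, then

$$k_i\ge\lceil m/2\rceil,\qquad k_j\le M-2\quad(j\ne i),\tag{8}$$

and so the other two Rⱼ contain no 2. In each of the following cases we find enough equal parts for Proposition 4 to supply a seed of cost at most 3, which is a contradiction.

### Case 1: no Rᵢ contains M parts equal to 2

Let nᵢ be the number of 2s in Rᵢ. Put n=Σnᵢ and κ=min kᵢ. Either n=0 and κ≤M−1, or else n≤M−1 and κ≤M−2.

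Since rⱼ≤(p+nⱼ)/3, inequality (7) gives rᵢ≥p/3−2−κ−(n−nᵢ)/3. The number of 3s in Rᵢ is at least

$$4r_i-p-2n_i\ \ge\ \frac p3-8-4\kappa-2n\ \ge\ \frac p3-6M+2 .$$

By (5), this exceeds ⌊m/3⌋−1. In the tightest range, 8≤m≤13, it is at least 113/3−34>3. So each λᵢ has at least ⌊m/3⌋ parts equal to 3, and there is a seed of type (3,3,3).

### Case 2: R₁ contains at least M parts equal to 2

Now (8) holds with i=1, and all parts of R₂ and R₃ are at least 3. Since r₁≤(p−1)/2, inequality (7) gives

$$r_2+r_3\ge\frac{p+1}2-M.\tag{9}$$

**Case 2a: both λ₂ and λ₃ have fewer than ⌊m/3⌋ parts equal to 3.** We show that each has at least ⌊m/4⌋ parts equal to 4. This gives a seed of type (2,4,4).

If m≥14, then r₂,r₃≤(p+m/3)/4. By (9) and (5), the number of 4s in Rᵢ, for i=2,3, is at least

$$5r_i-p-\frac{2m}3\ \ge\ \frac p4-\frac{5m}2-\frac{13m}{12}\ >\ \frac m4 .$$

If m≤13, then for i=2,3 the kᵢ-th smallest part of λᵢ is at least 4. Otherwise m≤3kᵢ≤3(M−2)≤m, so λᵢ would have m/3 parts equal to 3. Hence r₂,r₃≤(p−1)/4. By (9) and (5), the number of 4s in Rᵢ is at least

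$$5r_i-p\ \ge\ \frac{p+15}4-5M\ \ge\ 2 .$$

The kᵢ-th smallest part is then also 4. So λᵢ has at least 3≥⌊m/4⌋ parts equal to 4.

**Case 2b: one of them, say λ₂, has at least ⌊m/3⌋ parts equal to 3.** Then ⌈m/3⌉≤k₂≤M−2, which forces m=12 or m≥14. Since r₂≤(p−1)/3, inequality (7) gives

$$\ell(\lambda_3)=r_3+k_3\ge\frac{p-7}6 .$$

Put N=⌊(m−1)/6⌋. If some c≤6 occurs at least N times in λ₃, there is a seed of type (2,3,c). Otherwise

$$p+m\ \ge\ 7\ell(\lambda_3)-21(N-1).$$

For m≥14 this implies p≤27m−98, contrary to (5). For m=12 it gives p+12≥7⌈(p−7)/6⌉. This forces p≤121, hence p=113, and then it reads 125≥126.

Every case is contradictory, so Theorem A holds for three branch points. ∎

## 5. Theorem B for three branch points

Suppose there is a sequence of exceptional three-point data of fixed genus g∈{1,2} with d→∞, where d is prime to 6 if g=1. Pass to a subsequence along which, for all i and a, the proportion of d contributed by the parts of λᵢ equal to a tends to a limit δᵢ(a).

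We have Σℓ(λᵢ)/d→1, and parts larger than A contribute at most 3/A to this ratio. Hence

$$\sum_{i}\sum_a\frac{\delta_i(a)}a=1 .$$

Let aᵢ be the least a with δᵢ(a)>0, or ∞ if there is none. Then Σ1/aᵢ≥1. After reordering, one of the following holds:

1. a₁=1;
2. a₁=a₂=2;
3. (a₁,a₂,a₃)=(2,3,c) with c∈{3,4,5};
4. (a₁,a₂,a₃) is (3,3,3), (2,4,4) or (2,3,6), and δᵢ(aᵢ)=1 for all i.

When m=o(d), each λᵢ with aᵢ finite eventually has enough parts aᵢ for any seed of degree m. In case 4 this holds for all m<d/2. In that case, write the corresponding Euclidean orbifold as 𝓔/μₙ, where n∈{3,4,6} and 𝓔=C/Λ, with Λ the ring of Gaussian or Eisenstein integers.

**Genus 1.** By the prime number theorem for progressions, choose primes p<d with p≡d (mod 12) and p/d→1. Then m=d−p is a multiple of 12. The four cases have the following seeds of cost 1.

1. The map z^m, with its two ramification points free.
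2. The dihedral cover (2^{m/2}),(2^{m/2}),(m/2,m/2), with the last two points free.
3. A triangulated sphere of size m in which all but two vertices have degree c. For c=3, take a cyclic cover of the tetrahedron branched at two vertices. For c=4, take a bipyramid. For c=5, take an antiprism with both ends coned off.
4. An isogeny onto 𝓔 of degree m/n followed by the quotient map, with one free point.

Theorem C gives a contradiction.

**Genus 2.** In cases 1 and 2, take primes p<d with p/d→1. Use z^m in case 1. In case 2, use the Chebyshev polynomial of degree m, with ±1 and ∞ free.

In case 3 we use maps of type (2,3,c) with three free points and a loop, possibly folded, based at a free vertex. Gluing two caps from §3 gives such maps of sizes m₀=1,2,3,4,6. For c=5 there are two more, both starting from the folded triangle [1,2].

* Cover the vertex carrying the fold, which becomes free of degree 3, and close with a cone. This has size 9.
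* Add a triangle and cover the vertex carrying the fold, which becomes free of degree 4. This gives a disc [3,2]. The same two steps, applied to the triangle with a monogon [1,3], give a disc [3,2] with an interior vertex of degree 5. Glue the two discs so that both boundary vertices have degree 5. This has size 19.

Along the loop we can repeatedly insert a tetrahedron, octahedron or icosahedron (for c=3,4,5), slit along an edge. Each insertion adds Q=12, 24 or 60 to the size and creates no free point.

For every d, some available m₀ makes d−m₀ prime to Q. For Q=12 or 24, one of 1,2,3,4 works. For Q=60, one of 1,2,3,4,6 works unless d≡6 or 28 (mod 30), and there we use 19 or 9 respectively. Choose primes p≡d−m₀ (mod Q) with p≤d−m₀ and p/d→1. We obtain seeds of degree d−p and cost 2.

In case 4 we use a theorem of Assing, Blomer and Li [ABL, Theorem 2.2]. For χ the nontrivial character modulo 3 or 4, it gives

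$$\sum_{d/2<\nu\le d-1}\Lambda_{\rm vM}(\nu)\,(1*\chi)(d-\nu)=\mathfrak S_\chi(d)\,d+O\big(d/(\log d)^2\big).$$

Here Λ_vM is the von Mangoldt function, and the explicit Euler product satisfies 𝔖_χ(d)≫1/log log d. Higher prime powers contribute O(d^{2/3}). So every large d can be written as p+|α|², with p>d/2 prime and 0≠α∈Λ.

Multiplication by α on 𝓔 descends to a map of degree |α|² on 𝓔/μₙ=P¹. With the three cone points of the source declared free, it has type (a₁,a₂,a₃) and cost 2.

In all four cases, Theorem C gives a contradiction. ∎

## 6. More than three branch points

To *merge* two partitions is to replace them by the cycle type of a product of two permutations of those types. If the merged datum is realizable, so is the original: factor the corresponding monodromy permutation. We quote the following results.

* **(E1)** If v(λ)+v(μ)≤d−1, then λ and μ can be merged to a partition ν with v(ν)=v(λ)+v(μ). Otherwise they can be merged to (d) or (d−1,1), unless both equal (2^k), in which case they can be merged to (k,k) [EKS, 4.2, 4.4, 4.5].
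* **(E2)** For d≠4, a datum containing (d) or (d−1,1) is realizable, unless it is (2^k),(2^k),(d−1,1) [EKS, 5.2, 5.3].
* **(E3)** The only exceptional data with d≤4 are (2,2),…,(2,2),(3,1) [EKS].
* **(E4)** For d=2k>4, a datum of genus at least 2 containing (k,k) is realizable. In genus 1 and for large d, the only exceptional datum containing (k,k) is (2^k),(5,3,2^{k−4}),(k,k) [BP].

We prove Theorems A and B by induction on the number n of partitions. Positive genus forces n≥3, and n=3 was treated above. So let n≥4. By (E3) we may assume d≥5. For Theorem B we may assume that d is large, since each degree has only finitely many data of a given genus.

Suppose first that two partitions equal (2^k). This cannot happen in Theorem B(b). Merging them gives a datum of genus g−1 containing (k,k). By (E4) it is realizable, unless g=2 and the original datum is (1).

Now suppose that at most one partition equals (2^k). If some pair has v(λ)+v(μ)≤d−1, merge it by (E1). The new datum has the same degree and genus. It has at most two partitions (2^k), so it is not (1), and induction applies.

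Otherwise every pair has v(λ)+v(μ)≥d. Merge a pair to (d) or (d−1,1), choosing the pair to include (2^k) if that partition is present. The new total Σv is even and at least (d−2)+d, so the result is a datum. It is realizable by (E2).

This completes the proofs of Theorems A and B. ∎
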